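# Near-linear-time, Optimal Vertex Cut Sparsifiers in General Directed Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a directed graph with $n$ vertices and $m$ edges, and let $S,T$ be terminal sets with $|S\cup T|=k$. A *vertex cut sparsifier* of $G$ is a small graph containing the terminals that has the same minimum $(A,B)$-vertex cut size as $G$, for all $A\subseteq S$ and $B\subseteq T$. Kratsch and Wahlström compute one with $O(k^3)$ vertices by repeatedly inverting an $n\times n$ matrix. He, Li and Wahlström obtained the optimal size $O(k^2)$ in time $\tilde O((m+n)k^{O(1)})$, provided that $G$ is acyclic.

We prove their theorem for all directed graphs, including the guarantee that every closest minimum cut is retained. To our knowledge, near-linear dependence on the size of a general digraph previously required exponential dependence on $k$. The main tool is a structure theorem: in near-linear time, and without losing any minimum terminal cut, every network can be contracted to one of directed cutwidth polynomial in $k$ and $\log(m+n)$.

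## 1 Introduction

Let $G$ be an unweighted directed graph with terminal sets $S$ and $T$, which may overlap. We want to replace $G$ by a graph whose size depends only on $k=|S\cup T|$, while preserving the size of a minimum vertex cut from $A$ to $B$ for every $A\subseteq S$ and $B\subseteq T$. Cuts may contain terminals.

The *cut-covering lemma* of Kratsch and Wahlström [12] gives such a sparsifier with $O(k^3)$ vertices. It underlies polynomial kernels for Odd Cycle Transversal and related problems. Its algorithm is slow, because it repeatedly represents a gammoid by inverting a matrix indexed by all vertices. He, Li and Wahlström [9] showed that a topological ordering improves both the size and the time. For acyclic $G$ they obtain $O(k^2)$ vertices, which is optimal, in near-linear time. They conjectured the same size for all digraphs, and noted that their representation is not known to be computable faster than matrix multiplication once cycles are present.

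In this paper we remove the assumption of acyclicity. We never represent the gammoid of $G$ itself. Instead we show that, as far as terminal cuts are concerned, every digraph is almost acyclic. The *width* of a vertex ordering is the largest number of edges that go from a suffix to the complementary prefix, so topological orderings are those of width zero. Our central theorem is most conveniently stated for edge cuts.

**Theorem 1.** *Let $G$ be a directed multigraph with disjoint sets $S$ of sources and $T$ of sinks. Suppose that there are at most $k$ terminals and at most $k$ edges incident with them. In time $\tilde O((m+n)k^{O(1)})$ we can find, with high probability, disjoint sets of non-terminals, called* cores, *and an ordering of the graph $G^\circ$ obtained by contracting each core, such that:*

*(a) for all $A\subseteq S$ and $B\subseteq T$, no minimum $(A,B)$-edge cut of $G$ splits a core;*

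*(b) the ordering has width $O(k^8\log^9(m+n))$.*

We also extend the method of [9] from width zero to small width. Together, these give our main result.

**Theorem 2.** *Given any directed graph $G$ with terminal sets $S,T$ and $k=|S\cup T|$, in time $\tilde O((m+n)k^{O(1)})$ we can find, with high probability, a set $P$ of $O(k^2)$ vertices that contains the minimum $(A,B)$-vertex cut closest to $B$, for all $A\subseteq S$ and $B\subseteq T$. A vertex cut sparsifier on $P$ can be built within the same time.*

The size bound follows from a short argument (Lemma 9). The main contribution is the running time. Its exponents are much larger than those of [9], and we have not optimized them.

The proof of Theorem 1 starts from a dichotomy. A strongly connected part of $G$ either has a small separator or contains a highly connected set. In the second case, submodularity yields two cuts of size at most $k$ such that everything between them can be contracted. However, these two cuts depend on the whole graph, and there are too many parts to run a flow computation in $G$ for each.

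We therefore compute the two cuts using only the part itself and a subgraph $H$ that is simple enough to compress. The resulting contractions are safe for those pairs $(A,B)$ whose maximum flow $H$ already carries. The contracted graph also shows how to enlarge $H$ so that *all* other pairs gain a unit of flow, although we never identify any such pair. Minimum-cost flow duality ensures that the width of $H$ grows only additively. After $k$ rounds, $H$ carries every maximum flow and all contractions are safe.

**Related work.** Koana and Kumabe [11] recently made the $O(k^3)$ construction deterministic, in polynomial time. Linear dependence on $m+n$ can be obtained by treating the $2^{O(k)}$ pairs $(A,B)$ separately; Anand et al. [1] refine this for cuts of bounded size. For undirected edge cuts of size at most $c$, Chalermsook et al. [3] obtain near-linear time with exponential dependence on $c$. Haeupler, Jiang and Saranurak [8] approximate the flows of a digraph by those of a DAG within a factor $n^{o(1)}$. They ask whether this can close the gap in sparsifier size between DAGs and general digraphs, even approximately.

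Several of our ingredients have earlier sources. Lemma 9 uses the pair of gammoids and the vertex copies of [12, 9], with Mason's representation [14]. Sampling vertices to detect balanced separators is due to Feige and Mahdian [6]. Certifying connectivity by routing bisections comes from Khandekar, Rao and Vazirani [10]. The dichotomy between separators and highly connected sets is standard in parameterized algorithms [5]. Lemma 12 follows the use of precomputed mimicking networks in [2]. Theorem 1 is similar in spirit to the undirected treewidth reduction of [13], and Lemma 11 to the cutwidth bounds for minimal Steiner networks in [7].

## 2 Preliminaries

All graphs are directed and loopless, and $|D|$ is the number of vertices plus edges of $D$. We write $M$ for the size of the input graph. A quantity is *small* if it is bounded by a fixed polynomial in $k$ and $\log M$. A running time is *near-linear* if it is $M$ times a small quantity. "With high probability" means with error at most $M^{-C}$, for any prescribed constant $C$. Proofs of results marked ★ are in the appendix.

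**Definition 3 (Vertex Cut).** An *$(A,B)$-cut* in $D$ is a vertex set meeting every path from $A$ to $B$, including paths of length zero. Its minimum size is $\operatorname{mincut}_D(A,B)$. A minimum cut $C$ is *closest to $B$* if it is the only $(C,B)$-cut of size at most $|C|$.

It is standard that exactly one minimum cut is closest to $B$.

**Definition 4 (Torso).** For $P\supseteq S\cup T$, the *torso* of $D$ on $P$ has an edge $(u,v)$, for distinct $u,v\in P$, whenever $D$ has a path from $u$ to $v$ with no inner vertex in $P$.

A subset of $P$ separates two terminal sets in the torso exactly when it does so in $D$. So if $P$ contains a minimum cut for every pair $(A,B)$, the torso is a vertex cut sparsifier. It is computed by $|P|$ graph searches.

**Definition 5 (Network).** A *network* is a multigraph $G$ with disjoint terminal sets $S,T$, such that no edge enters $S$ or leaves $T$, $|S\cup T|\le k$, and at most $k$ edges are incident with terminals. A *query* is a pair $A\subseteq S$, $B\subseteq T$.

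Let $\partial_GU$ be the set of edges leaving $U$. For any vertex sets $A,B$, an *$(A,B)$-edge cut* is a set $U\supseteq A$ disjoint from $B$, and its size is $|\partial_GU|$. The minimum size is $\lambda_G(A,B)$, which is infinite if $A$ meets $B$. The function $|\partial_G U|$ is submodular. Subgraphs of a network keep all its vertices.

Flows are integral. The *demand* of a flow is its vector of net outflows, its *supply* is the sum of the positive entries of that vector, and its *congestion* is its largest value on an edge. An integer vector $b$ of sum zero is the demand of a flow of congestion at most $c$ if and only if $b(U)\le c|\partial_GU|$ for all $U$. For supply $\sigma$, augmenting paths find the flow or a violating set in time $O((\sigma+1)|G|)$.

**Definition 6 (Width).** A *gap* of a vertex ordering is a partition into a prefix and a suffix. The *width* of the ordering is the maximum number of backward edges crossing a gap. Its *total width* is the maximum number of edges crossing a gap in either direction.

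Halving an ordering recursively gives a binary tree of intervals, which we call *dyadic*.

The *vertex form* $D(G)$ of a network has a vertex for each edge of $G$, and $k+1$ copies of each non-terminal. For $e=(u,v)$, it has edges from all copies of $u$ to $e$ and from $e$ to all copies of $v$. Terminals and queries are translated by replacing each terminal with its incident edges.

A vertex cut of size at most $k$ in $D(G)$ misses some copy of each non-terminal, so it remains a cut when all copies are removed from it. Hence the minimum cuts of a query in $D(G)$ are exactly the sets $\partial_GU$ for its minimum edge cuts $U$. An ordering of $G$ of width $w$ gives an ordering of $D(G)$ of width at most $2(k+1)w$: replace each vertex by its copies, followed by its outgoing edges.

For a simple digraph $D$, let $W$ be the adjacency matrix with an independent variable $x_e$ for each edge. The *walk matrix* is $\Gamma_D=(\mathrm{Id}-W)^{-1}$. As a power series, its $(u,v)$ entry is the total weight of the walks from $u$ to $v$. The next lemma is classical; see [14, 4].

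**Lemma 7 (★ Rank).** *For all vertex sets $A,B$, $\operatorname{rank}\Gamma_D[A,B]=\operatorname{mincut}_D(A,B)$. If $|A|=|B|$, then $\det(\mathrm{Id}-W)\det\Gamma_D[A,B]$ is a polynomial. Its monomials are the edge sets of the vertex-disjoint systems of $|A|$ paths from $A$ to $B$ and any number of cycles.*

Let $\Phi$ be a set of edges, with list of heads $\mathrm{hd}$, list of tails $\mathrm{tl}$, and diagonal weight matrix $\Delta$. Writing $\Gamma'=\Gamma_{D-\Phi}$, the Woodbury identity reads

$$\Gamma_D=\Gamma'+\Gamma'[\cdot,\mathrm{tl}]\,\bigl(\Delta^{-1}-\Gamma'[\mathrm{hd},\mathrm{tl}]\bigr)^{-1}\,\Gamma'[\mathrm{hd},\cdot].\tag{1}$$

**Lemma 8 (★ Fast Evaluation).** *Given an ordering of $D$ of width $w$, we can compute $\det(\mathrm{Id}-W)$, and multiply $\Gamma_D$ by $r$ vectors on either side, using $|D|(r+w+\log|D|)^{O(1)}$ field operations.*

We describe our algebraic algorithms as deterministic computations with rational functions in the edge variables. They invert or test for zero only minors of matrices built from walk matrices, coefficients of such minors, and ratios of these. All have degree $M^{O(1)}$. To run the algorithms, we substitute random elements of a sufficiently large prime field of size $M^{O(1)}$. By the Schwartz–Zippel lemma and a union bound, with high probability the output is that of the symbolic computation.

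## 3 Graphs of Small Width

This section gives three tools for graphs that come with an ordering of small width. The first extends the cut-covering theorem of [9]. A formal parameter $t$ takes over the role of the topological ordering there.

**Lemma 9 (Covering Lemma).** *Let $D$ be a simple digraph of size $M^{O(1)}$, with an ordering of width $w$ and with $|S|,|T|\le\ell$. In time $|D|(\ell+w+\log M)^{O(1)}$ we can find, with high probability, a set of $O(\ell^2)$ vertices containing the minimum $(A,B)$-cut closest to $B$, for all $A\subseteq S$ and $B\subseteq T$.*

*Proof.* Divide the ordering into at most $2\ell^2$ intervals, called *blocks*. We show how to select at most $\ell^2$ blocks that, together with $T$, contain all the closest cuts.

Give an edge $e$ weight $x_e$ if it lies within a block, and weight $tx_e$ otherwise. Let $W$ and $\Gamma$ be the resulting matrices, and put $a_u=\Gamma[S,u]$. Separately, add to $D$ a copy $u'$ of each vertex $u$, with the same out-neighbours and no in-neighbours. Let $\Gamma^+$ be the walk matrix of this graph in fresh variables, not involving $t$, and put $b_u=\Gamma^+[u',T]$. Define the $S\times T$ matrix $z_u=a_ub_u$.

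Let $\mathcal O$ be the ring of rational functions in $t$ with no pole at $t=0$, over the field generated by the other variables. We find a set $\mathcal B$ of at most $\ell^2$ vertices such that every $z_u$ is an $\mathcal O$-linear combination of the matrices indexed by $\mathcal B$. To do so, insert the vertices one at a time. Whenever there are $\ell^2+1$ of them, compute a linear dependency by Cramer's rule, and discard a vertex whose nonzero coefficient has least order in $t$.

**Claim.** *If $C$ is the minimum $(A,B)$-cut closest to $B$ and $v\in C\setminus T$, then $\mathcal B$ meets the block of $v$.*

*Proof.* Let $R$ be the set of vertices of $D-C$ that can reach $B$ in $D-C$. Then $R$ is disjoint from $A$, and every edge entering $R$ comes from $C$. By Menger's theorem there are $|C|$ disjoint paths from $A$ to $B$, each meeting $C$ once.

We first show that $\operatorname{mincut}(C\cup\{v'\},B)=|C|+1$. A smaller cut would be a $(C,B)$-cut, and so would equal $C$. But the path through $v$ gives a path from $v'$ to $B$ that avoids $C$. By Lemma 7, there is therefore a column vector $\beta$, supported on $B$ and not involving $t$, such that
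$$\Gamma^+[C,T]\beta=0\quad\text{and}\quad b_v\beta\ne0.$$
If $u\notin C\cup R$, then $C$ separates $u'$ from $B$. So the restriction of $b_u$ to $B$ is spanned by the rows of $\Gamma^+[C,B]$, and $b_u\beta=0$.

Next, $\Gamma[A,C]$ has rank $|C|$. Choose a row vector $\alpha$ supported on $A$ such that $f(u)=\alpha a_u$ is $1$ at $v$ and $0$ on $C\setminus\{v\}$. We have $f=\alpha+fW$. Restricting this identity to $R$ gives
$$f|_R=W[v,R]\,(\mathrm{Id}-W[R,R])^{-1}.$$
The right side has no pole at $t=0$, and at $t=0$ all edges between blocks vanish. So $f(u)\in t\mathcal O$ for each $u\in R$ outside the block of $v$.

Thus $\alpha z_u\beta=f(u)(b_u\beta)$ lies in $t\mathcal O$ for every $u$ outside the block of $v$, whereas $\alpha z_v\beta$ does not. Hence $z_v$ is not an $\mathcal O$-linear combination of matrices from other blocks. ◁

For the running time, multiply all $a_u$ by $\det(\mathrm{Id}-W)$. This does not change the dependencies. By Lemma 7, each monomial now describes a path together with disjoint cycles. Such a system crosses a gap at most $w$ times backward, and so at most $w+1$ times forward. The entries are therefore polynomials in $t$ of degree at most $2\ell^2(2w+1)$. We obtain them by applying Lemma 8 at enough nonzero values of $t$ and interpolating. Each $b_u$ is a combination of the rows $\Gamma^+[y,T]$ over the out-neighbours $y$ of $u$, and Lemma 8 computes these rows. Each dependency costs $(\ell+w)^{O(1)}$ operations.

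Finally, start with the candidate set $Z=V(D)$. Choose blocks with at most $\lceil |Z|/(2\ell^2)\rceil$ candidates each, and keep only the candidates in blocks that meet $\mathcal B$. At most $|Z|/2+\ell^2$ remain. After $O(\log M)$ repetitions, output $Z\cup T$. ∎

The second tool removes almost all forward edges across every gap.

**Lemma 10 (Pruning Lemma).** *Let $G$ be a network of size at most $M$ with an ordering of width $w$. In time $|G|(k+w+\log M)^{O(1)}$ we can find, with high probability, a subgraph that has the same value of $\lambda$ on every query, and in which this ordering has total width $(k+w+\log M)^{O(1)}$.*

*Proof.* We delete edges from $D=D(G)$, whose ordering has width $w'\le2(k+1)w$. Write $S,T$ for the terminal sets of $D$. Throughout, $D$ means the current graph.

Let $I$ be a dyadic interval with halves $I_1,I_2$. Let $\Phi_I$ consist of the edges going from the second half to the first half of $I$ or of an ancestor of $I$. Let $S_I$ be $S$ together with the heads of these edges, and let $T_I$ be $T$ together with their tails. Both sets have size $O(k+w'\log M)$.

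In $D-\Phi_I$, no walk leaves $I$ and returns, and no walk goes from $I_2$ to $I_1$. Let $E_I$ be the set of edges from $I_1$ to $I_2$, and let $\Gamma'=\Gamma_{D-\Phi_I}$. A walk uses at most one edge of $E_I$, so
$$\Gamma'[S_I,T_I]=Y+\sum_{(u,v)\in E_I}x_{uv}\,a_ub_v,\qquad a_u=\Gamma'[S_I,u],\quad b_v=\Gamma'[v,T_I].\tag{2}$$
Here $Y$, $a_u$ and $b_v$ have entries in the field $\mathbb K$ generated by the variables outside $E_I$. We keep a subset of $E_I$ whose matrices $a_ub_v$ form a basis of their span, and delete the rest.

This step preserves all terminal cut sizes. Indeed, the old matrix (2) is obtained from the new one by adding to each kept variable a $\mathbb K$-linear combination of the deleted variables. The substituted expressions are algebraically independent over $\mathbb K$, so the substitution is a field embedding. By (1), it maps the new $\Gamma_D[S,T]$ to the old one. Embeddings preserve rank, and Lemma 7 applies.

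We perform this step on $I$, then recursively on $I_1$, and then on $I_2$. The call on $I$ receives two matrices describing walks in $D-\Phi_I$:

- $\mathsf{In}$, indexed by $S_I\times I$, sums the walks whose only vertex in $I$ is the last;
- $\mathsf{Out}$, indexed by $I\times T_I$, sums the walks whose only vertex in $I$ is the first.

Deletions inside $I$ affect neither. At the root, they consist of unit vectors. Using Lemma 8, the call computes the vectors in (2) as
$$a=\mathsf{In}[\cdot,I_1]\,\Gamma_{D[I_1]},\qquad b=\Gamma_{D[I_2]}\,\mathsf{Out}[I_2,\cdot].$$
After pruning $E_I$, it passes $\mathsf{In}[\cdot,I_1]$ and $\mathsf{Out}[I_1,\cdot]+W[I_1,I_2]b$ to $I_1$. When that call returns, it recomputes $a$, and passes $\mathsf{In}[\cdot,I_2]+aW[I_1,I_2]$ and $\mathsf{Out}[I_2,\cdot]$ to $I_2$. Each child adds unit vectors for its new heads and tails, which lie inside it. The work at $I$ is $|D[I]|(k+w+\log M)^{O(1)}$, and intervals at the same depth are disjoint.

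At the end, a gap is crossed by at most $w'$ backward edges, and by at most $|S_I||T_I|$ forward edges for each of $O(\log M)$ intervals $I$. Keep an edge of $G$ if it enters a terminal or if its vertex in $D$ still has an outgoing edge. Paths between terminals of $D$ use only kept edges of $G$, so $\lambda$ is preserved. Apart from at most $k$ terminal edges, each kept edge crossing a gap accounts for a distinct edge of $D$ crossing the corresponding gap. ∎

The third tool adds a flow to a graph at an additive cost in width.

**Lemma 11 (Rerouting Lemma).** *Let $J$ be a spanning subgraph of a multigraph $D$, with an ordering of width $a$. Suppose that a demand of supply $\sigma$ can be routed in $D$ with congestion at most $c$. In time $\tilde O((\sigma+1)|D|)$ we can find such a flow $f$, and an ordering of $J\cup\operatorname{supp}f$ of width at most $a+2\sigma$.*

*Proof.* Give the edges of $J$ cost $0$ and all other edges cost $1$. The successive shortest path algorithm returns a minimum-cost flow $f$ and potentials $\pi$ such that, for every edge $e=(u,v)$,
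$$f(e)<c\ \Rightarrow\ \pi(v)\le\pi(u)+\operatorname{cost}(e),\qquad f(e)>0\ \Rightarrow\ \pi(v)\ge\pi(u)+\operatorname{cost}(e).$$
Sort the vertices by decreasing potential, breaking ties by the old ordering. Fix a gap, and choose $\theta$ so that potentials are at least $\theta$ before it and at most $\theta$ after it. Consider a backward edge $(u,v)$ of $J\cup\operatorname{supp}f$ that crosses the gap.

If $\pi(u)=\pi(v)$, both equal $\theta$, and the edge belongs to $J$. All such edges cross one gap of the old ordering backward, so there are at most $a$ of them.

Otherwise $\pi(v)>\pi(u)$. Then the edge carries flow, and it leaves $\{\pi<\theta\}$ or $\{\pi\le\theta\}$. No flow enters either set, so at most $\sigma$ units leave each. ∎

## 4 Vertex Cut Sparsifier for General Digraphs

Fix a network $G$ of size $M$. We first describe one round of the algorithm. It is given a subgraph $H$ of $G$, with an ordering of small total width. For a nonempty set $X$ of non-terminals, write
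$$G_X=H\cup G[X].$$
The next lemma lets us compute flows in $G_X$ without reading all of $H$.

**Lemma 12 (Local Graph Lemma).** *After near-linear preprocessing, the following holds with high probability. Given $X$, we can build a graph $\widehat G_X$ containing $G[X]$ and the terminals, in time $|G[X]|$ times a small factor. For every $0/1$ flow in one of $G_X,\widehat G_X$ with demand supported on $X\cup S\cup T$, the other has a $0/1$ flow with the same demand and the same values on $G[X]$.*

*Proof.* Let $\gamma$ be the total width of $H$. Each interval $I$ of its ordering has at most $2\gamma$ boundary edges. For each dyadic interval $I$ without terminals, we build a gadget of size $\gamma^{O(1)}$ with the same boundary edges. A set of entering edges will be linkable to an equally large set of leaving edges, by edge-disjoint paths through the gadget, exactly when it is linkable through $H[I]$.

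A single vertex is its own gadget. For a longer interval, join the gadgets of its halves and take the line digraph, with the entering and leaving edges as terminals. This graph has small size, so any ordering of it has small width. Lemma 9 and the torso reduce it to $O(\gamma^2)$ vertices. Split each vertex back into an edge. In total we solve $O(M)$ instances of small size.

The vertices outside $X\cup S\cup T$ split into $O((|X|+k)\log M)$ dyadic intervals. Replace each by its gadget. A $0/1$ assignment to the boundary of an interval extends to a flow conserved inside it exactly when the used entering edges can be linked to the used leaving edges. This gives the correspondence of flows. ∎

### Finding the cores

Let $c$ be a sufficiently large constant multiple of $\lceil\log M\rceil$. Put $q=2c^2k^2$, and let $N$ be the least power of two with $N\ge(q+1)^2$.

Suppose that $G[X]$ is strongly connected. Draw $N$ independent uniform samples from $X$, indexed by the group $\mathbb Z_2^{\log_2N}$. Samples are always counted with multiplicity. A vertex set is *light* if it contains at most $q$ samples.

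Each non-constant character $\chi$ of the group assigns a sign to each sample. Let $b_\chi(v)$ be the sum of the signs of the samples at $v$. We call the $2(N-1)$ demands $\pm b_\chi$ the *bisections*. Each sums to zero and has supply at most $N$.

**Lemma 13 (Sampling Lemma).**

*(a) Suppose that a graph $J$ routes each bisection with congestion at most $c$. If $|\partial_JU|\le k$, then $U$ or its complement is light. If in addition $U$ is a union of two light sets, then $U$ is light.*

*(b) With high probability, the following holds for every nonempty edge set $F$ of $G[X]$. Each strongly connected component of $G[X]-F$ that misses more than $c|F|$ samples has at most $(1-1/N)|X|$ vertices.*

*Proof.* (a) Let $U$ contain $s$ samples. The flows give $|b_\chi(U)|\le ck$ for all non-constant $\chi$. By Parseval's identity,
$$s(N-s)=\sum_{\chi\ne1}b_\chi(U)^2\le Nc^2k^2.$$
Hence $\min(s,N-s)\le q$. The second statement follows because $N>3q$.

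(b) For a fixed $F$, at most one component has more than $(1-1/N)|X|$ vertices. The probability that it misses at least $j=c|F|+1$ samples is at most $\binom NjN^{-j}\le1/j!\le2^{-c|F|}$. Summing over $F$ gives at most $\sum_{i\ge1}(M2^{-c})^i$. ∎

We now decompose $G$. List its strongly connected components in topological order. Each component $X$ with at least two vertices is a *node*; it contains no terminals. To process a node, draw its samples and try to route every bisection in $G[X]$ with congestion at most $c$.

**Case 1: some bisection $b$ cannot be routed.** We obtain $U\subseteq X$ with $b(U)>c|F_X|$, where $F_X=\partial_{G[X]}U$. Both $U$ and $X\setminus U$ contain more than $c|F_X|$ samples, so $|F_X|\le N$. Split $X$ into the ordered parts $X\setminus U$ and $U$. The backward edges between the parts are exactly $F_X$.

**Case 2: all bisections can be routed.** Choose $q+1$ disjoint groups of $q+1$ samples each, and let $Q_0,\dots,Q_q$ be their vertex sets. Put
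$$\mu=\min_i\lambda_{G_X}(S,Q_i)\le k.$$
Every light set avoids some $Q_i$, so every light $U\supseteq S$ has $|\partial_{G_X}U|\ge\mu$. Call such a set *tight* if equality holds. By Lemma 13(a), the tight sets are exactly the $(S,Q_i)$-edge cuts of size $\mu$, over all $i$.

The intersection of two tight sets is light and contains $S$. By submodularity, their union has at most $\mu$ leaving edges. The union is light by Lemma 13(a), and hence tight. So there is a unique maximal tight set $L$, and
$$p\notin L\quad\Longleftrightarrow\quad\lambda_{G_X}(S\cup\{p\},Q_i)>\mu\ \text{ for all }i.\tag{3}$$
We find $L\cap X$ by $q+1$ maximum flows in $\widehat G_X$. It consists of the vertices of $X$ that cannot reach $Q_i$ in the residual graph, for some $i$ attaining $\mu$.

Reversing all edges, and using $T$ in place of $S$, defines $\mu'\le k$ and a light set $L'\supseteq T$ with $\mu'$ entering edges in $G_X$. The *core* of $X$ is
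$$K=X\setminus(L\cup L').$$
It is nonempty because $N>2q$. Split $X$ into the ordered parts
$$X\cap L',\qquad K,\qquad (X\cap L)\setminus L'.$$
Let $F_X$ be the set of backward edges between these parts. Each enters $L'$ or leaves $L$, so $|F_X|\le2k$.

In both cases, replace each part other than a core by its strongly connected components in topological order. Process those with at least two vertices as new nodes. At the end we have an ordered list of disjoint cores and single vertices. Contracting the cores and deleting loops gives an ordered network $G^\circ$.

**Lemma 14 (Decomposition Lemma).** *With high probability, the recursion has depth at most $h=\lceil N\ln M\rceil$, it takes near-linear time, and the ordering of $G^\circ$ has width at most $w=hN$.*

*Proof.* A child of $X$ is a strongly connected component of $G[X]-F_X$. It is a proper subset of $X$, so $F_X$ is nonempty. It also misses more than $c|F_X|$ samples; in Case 2 this is because it is light and $N-q>2ck$. Lemma 13(b) now bounds the depth.

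A node requires a small number of flows of small supply, in $G[X]$ or $\widehat G_X$. Nodes at the same depth are disjoint, which gives the running time.

A backward edge across a gap belongs to $F_X$ for a node $X$ that has vertices on both sides of the gap. These nodes form a chain, and each has $|F_X|\le N$. ∎

### Enlarging the subgraph

The cores may be split by a minimum cut of $G$, because they were computed using $H$. We next identify the cuts that cannot split them, in a form that needs only a few flows.

**Definition 15 (Certificate).** Let $K$ be the core of $X$, and let $\Pi\subseteq K$. A graph $J$ with $H\subseteq J\subseteq G$ *certifies* $\Pi$ if:

1. $J[X]$ routes every bisection of $X$ with congestion at most $c$;
2. for all $p\in\Pi$ and all $i$ with $p\notin Q_i$, the graph $H\cup J[X]$ has a $0/1$ flow of value $\mu+1$ from $S\cup\{p\}$ to $Q_i$, and one of value $\mu'+1$ from $Q_i$ to $T\cup\{p\}$.

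By (3) and its reversed version, $G$ certifies all of $K$.

**Lemma 16 (Core Lemma).** *Suppose that $J$ certifies $\Pi$. Let $(A,B)$ be a query, and let $U$ be an $(A,B)$-edge cut with $|\partial_JU|=\lambda_H(A,B)$. Then $\Pi\subseteq U$ or $\Pi\cap U=\emptyset$.*

*Proof.* Write $\partial$ for leaving edges in $H\cup J[X]$. This graph contains $H$ and is contained in both $J$ and $G_X$. Since $|\partial U|\le k$, either $U$ or its complement is light.

Suppose that $U$ is light. The set $U\cap L$ is an $(A,B)$-edge cut, so
$$|\partial(U\cap L)|\ge\lambda_H(A,B)\ge|\partial U|.$$
Submodularity gives $|\partial(U\cup L)|\le|\partial L|\le\mu$. By Lemma 13(a), $U\cup L$ is light, so it avoids some $Q_i$. If it contained a vertex $p\in\Pi$, it would be an $(S\cup\{p\},Q_i)$-edge cut of size at most $\mu$, contrary to the certificate. Hence $\Pi\cap U=\emptyset$.

If the complement of $U$ is light, the reversed argument with $L'$ gives $\Pi\subseteq U$. ∎

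**Lemma 17 (Augmentation Lemma).** *There is a small quantity $\delta$, depending only on $k$ and $M$, with the following property. Given a subgraph $H$ of $G$ with an ordering of small width $a$, in near-linear time we can find, with high probability, a subgraph $H'$ with an ordering of width at most $a+\delta$, such that every query satisfies*
$$\lambda_{H'}(A,B)\ge\min\{\lambda_H(A,B)+1,\ \lambda_G(A,B)\}.$$

*Proof.* Replace $H$ by the output of Lemma 10. Its total width is now small, its width is still at most $a$, and its query values are unchanged. Run the decomposition to obtain $G^\circ$.

Apply Lemma 10 to $G^\circ$, obtaining a subgraph $H^\circ$ of total width at most $\gamma$. Since the bound $w$ of Lemma 14 does not depend on $a$, neither does $\gamma$. Regard the edges of $H^\circ$ as edges of $G$. For each core $K$, let $\Pi_K$ be the set of their endpoints in $K$. Then $|\Pi_K|\le2\gamma$.

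**Claim.** *We can find a graph $H'\supseteq H\cup H^\circ$ that certifies every $\Pi_K$, together with an ordering of width at most $a+\delta$.*

*Proof.* For each node $X$ with a core $K$, compute the flows of Definition 15 for $\Pi_K$, in $G[X]$ and $\widehat G_X$. There are at most $g=2N+4\gamma(q+1)$ of them. Each has supply at most $N$ and congestion at most $c$. By Lemma 12 we may regard each as a flow in $G_X$, of which we store only the part on $G[X]$.

Let $f$ be one of these flows, and let $K'\subseteq X$ be any core, possibly $K$ itself. We bound the supply of the restriction of $f$ to $G[K']$. At most $cw$ units enter the prefix preceding $K'$, so at most $N+cw$ units leave that prefix. At most $cw$ units enter $K'$ from later vertices. Adding the supply of $f$ itself, the restriction has supply at most
$$\sigma=2N+2cw.$$
We may replace this restriction by any flow in $G[K']$ with the same demand and the same congestion bound, either $1$ or $c$. The result is still a flow of the required kind.

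Now process each core $K'$ separately. Start with $H[K']$, ordered as in $H$; its width is at most $a$. The core lies in at most $h$ nodes, so there are at most $hg$ restrictions to replace. Apply Lemma 11 in $G[K']$ to each in turn, adding the new support each time. We obtain an ordered subgraph of $G[K']$ of width at most $a+2\sigma hg$.

Let $H'$ consist of $H$, $H^\circ$ and the supports of all the modified flows. It certifies every $\Pi_K$. Order it by substituting the new ordering of each core into the ordering of $G^\circ$.

Consider a gap inside a core. A backward edge across it either lies within that core, or crosses one of the two adjacent gaps of $G^\circ$. Every other gap is a gap of $G^\circ$. So the width is at most $a+\delta$, where $\delta=2w+2\sigma hg$. Each node and each core needs only a small number of flows of small supply, so the time is near-linear. ◁

Suppose that a query has $\lambda_{H'}(A,B)=\lambda_H(A,B)$, and let $U$ be a minimum edge cut for it in $H'$. By Lemma 16, $U$ splits no $\Pi_K$. Place each contracted core on the side of its set $\Pi_K$, or arbitrarily if that set is empty. This gives an edge cut of $H^\circ$ of size at most $|\partial_{H'}U|$. Contraction cannot decrease $\lambda$, so
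$$\lambda_G(A,B)\le\lambda_{G^\circ}(A,B)=\lambda_{H^\circ}(A,B)\le\lambda_H(A,B).$$
Thus a query that does not gain a unit already has its full value. ∎

We can now prove the two theorems.

*Proof of Theorem 1.* Start with the edgeless subgraph and apply Lemma 17 $k$ times. The width never exceeds $k\delta$, so every round takes near-linear time. No query has value above $k$, so the final subgraph $H$ has $\lambda_H=\lambda_G$ on all queries.

Prune $H$ by Lemma 10 and run the decomposition once more. Since $G$ certifies every core, Lemma 16 with $J=G$ gives (a). Lemma 14 gives (b), as $N=O(k^4\log^4M)$. ∎

*Proof of Theorem 2.* Call the input digraph $G_0$. Build a network $G$ by replacing each vertex $v$ with an edge $(v^-,v^+)$, and each edge $(u,v)$ with two parallel edges $(u^+,v^-)$. For each $s\in S$, add a source with two edges to $s^-$. For each $t\in T$, add a sink with two edges from $t^+$. This network has at most $4k$ terminal edges.

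A flow between terminals never saturates both edges of a parallel pair, so no minimum edge cut contains such a pair. Identifying $v$ with $(v^-,v^+)$, the minimum cuts of each query are therefore the same in $G_0$ and $G$. By Theorem 1, they are also the same in $G^\circ$ and in $D=D(G^\circ)$.

Let $C$ be the minimum $(A,B)$-cut closest to $B$ in $G_0$. We check that it is closest in $D$ too. Let $C'$ be a $(C,B)$-cut of $D$ with $|C'|\le|C|$. Then $C'$ is a minimum $(A,B)$-cut, so it consists of vertices of $G_0$. Any path from $C$ to $B$ in $G_0$ gives a walk in $D$ that visits no other vertices of $G_0$. Hence $C'$ is a $(C,B)$-cut in $G_0$, and $C'=C$.

The graph $D$ has size $O(kM)$ and an ordering of small width. Apply Lemma 9 to it. Let $P$ consist of $S\cup T$ and the vertices of $G_0$ in the output, and return the torso of $G_0$ on $P$. ∎

## 5 Conclusions

Every directed graph with $k$ deletable terminals has a vertex cut sparsifier with $O(k^2)$ vertices that can be computed in time $\tilde O((m+n)k^{O(1)})$. The number of vertices is optimal by the lower bound in [9], and the dependence on $m+n$ is optimal up to logarithmic factors. Since the algorithm returns a cut-covering set of the original graph, it can replace the two-sided cut-covering lemma of [12] wherever that lemma is called.

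It remains to bring the exponent of $k$ close to that of the acyclic case. We also do not know a deterministic algorithm with this running time, even for DAGs. Finally, our method avoids representing the gammoid on all vertices of $G$, and we leave open whether such a representation can be computed in near-linear time.

## Appendix

**Proof of Lemma 7.** Let $V=V(D)$ and $|A|=|B|$. Jacobi's complementary minor identity gives
$$\det(\mathrm{Id}-W)\det\Gamma_D[A,B]=\pm\det\bigl((\mathrm{Id}-W)[V\setminus B,\,V\setminus A]\bigr).$$
A nonzero term on the right comes from a bijection $V\setminus B\to V\setminus A$ that maps each vertex to itself or to an out-neighbour. Its edges form disjoint paths from $A$ to $B$, together with disjoint cycles. The vertices of $A\cap B$ are paths of length zero. Every such system arises once, and different systems give different monomials.

So the minor is nonzero exactly when $A$ can be linked to $B$. For arbitrary $A$ and $B$, apply this to all square submatrices and use Menger's theorem. ∎

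**Proof of Lemma 8.** We treat row vectors; for column vectors, reverse the edges and the ordering. A single vertex is trivial. Otherwise split the ordering into halves $I_1,I_2$. Let $\Phi$ be the set of at most $w$ edges from $I_2$ to $I_1$, and let $\Gamma'=\Gamma_{D-\Phi}$. Append the unit vectors of the heads of $\Phi$ to the input vectors.

For each vector $y$ in the enlarged list, $y\Gamma'=(z_1,z_2)$, where
$$z_1=y|_{I_1}\Gamma_{D[I_1]},\qquad z_2=\bigl(y|_{I_2}+z_1W[I_1,I_2]\bigr)\Gamma_{D[I_2]}.$$
This takes one recursive call on each half, with at most $r+w$ vectors. The appended vectors give $\Gamma'[\mathrm{hd},\cdot]$, so (1) yields each $y\Gamma_D$. The determinant is the product of the two recursive determinants and $\det(\mathrm{Id}-\Gamma'[\mathrm{hd},\mathrm{tl}]\Delta)$.

The recursion has depth $O(\log|D|)$, and no call has more than $r+O(w\log|D|)$ vectors. Calls at the same depth work on disjoint induced subgraphs. Summing their work gives the bound. ∎
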